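\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\title{Stabilized Townes solitons with infinite lifetime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional cubic Schr\"odinger equation with a time-periodic nonlinear coefficient. For every bounded nonconstant coefficient with attractive mean, we construct a solution that stays close to the family of Townes solitons for all positive times. It converges to the sum of a Townes soliton and a small free wave. The width of the soliton can be made to grow more slowly than any power of $t$, and its power exceeds the critical value by an explicit multiple of the inverse fourth power of the width. The initial datum contains a specially prepared radiation tail.
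\end{abstract}

\section{Introduction}

The subject of this paper is the long-time behavior of the Cauchy problem
\begin{equation}\label{phys}
i\frac{\partial u}{\partial t}=\Big[-\frac12\Delta+g(t)|u|^2\Big]u,\qquad u(\cdot,0)\in H^1(\R^2),
\end{equation}
where $g$ is real, bounded and measurable, with period $2\pi/\Omega$ and mean $g_0<0$.

If $g$ is constant, the power $\|u\|_2^2$ has a critical value below which collapse is impossible. This value is the power of the \emph{Townes soliton}, the positive radial stationary state. The soliton is unstable, since arbitrarily small perturbations can make it collapse or spread \cite{Sulem,W83}.

Periodic modulation of $g$ was proposed as a remedy in optics \cite{Berge,Towers} and for matter waves \cite{SU,ACKM}. Formal averaging in Refs.~\cite{SU,ACKM} predicts that the width $\lambda$ moves in a potential well $-c_1\lambda^{-2}+c_2\lambda^{-6}$. Montesinos and P\'erez-Garc\'{\i}a \cite{MP} simulated Eq.~\eqref{phys} with $g=g_0+g_1\cos\Omega t$. They found that the modulus of the trapped structure stays within about $3\%$ of a Townes soliton, as conjectured in Ref.~\cite{MPT}, and they observed trapping over a range of $g_1$ and $\Omega$. Later, Itin, Watanabe and Morishita \cite{Itin} detected a steady outgoing flux and concluded that only slowly decaying states had been seen.

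The rigorous results known to us do not decide whether a stabilized soliton can live forever. They concern the reduced equation for the width \cite{MPT}, an averaged partial differential equation \cite{ZP,KPS}, or the convergence to the constant-coefficient flow as $\Omega\to\infty$ \cite{CS}. For a different, autonomous nonlinearity, Soffer \cite{Soffer} has recently constructed a global solution that approaches the Townes profile along a sequence of times, with widths lying between two powers of $t$.

We prove that for \emph{every} nonconstant $g$ as above, Eq.~\eqref{phys} has a solution that stays near the Townes family for all $t\ge0$ and converges to a Townes soliton plus a small free wave. In suitable units its width is comparable to $\exp(100\sqrt{\log t})$ for large $t$. The precise statement is Theorem~\ref{main}.

The idea is as follows. The errors of averaging are very small at large width, but at a fixed width they are not integrable in time. They become integrable if the width grows slowly. A wider soliton, however, rests in the well only if its excess power is smaller. We remove this excess during rare short intervals by means of weak beams hidden in the initial datum. The beams stimulate the emission of pairs of waves, a process observed in modulated condensates \cite{Clark}. A virial inequality shows that this operation leaves the soliton at the bottom of the well.

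Several tools are adapted from earlier work: high-order averaging \cite{Magnus,Neish}, almost conserved energies for low frequencies \cite{CKSTT}, weighted estimates with a logarithmic loss \cite{KSS}, and the construction of solutions from infinity by compactness \cite{Merle}. That a spatial tail can steer the scale of a soliton is known for other critical equations \cite{GNT}.

Section~\ref{methods} collects the analytical tools. In Sec.~\ref{stab} we state and prove the theorem and translate it to the original parameters. Section~\ref{concl} contains our conclusions.

\section{Analytical methods}\label{methods}

\subsection{Normalization and notation}

After the substitution $u(x,t)=(\Omega/|g_0|)^{1/2}\tilde u((2\Omega)^{1/2}x,\Omega t)$, and dropping the tilde, Eq.~\eqref{phys} becomes
\begin{equation}\label{nls}
iu_t+\Delta u+G(t)\cN(u)=0,\qquad \cN(u)=|u|^2u,\qquad G(t)=\frac{g(t/\Omega)}{g_0}=1+h(t).
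\end{equation}
We assume that $h$ is not zero almost everywhere. Let $p,q$ be the $2\pi$-periodic functions of zero mean with $\dot p=h$ and $\dot q=p$, and let $\sigma^2>0$ be the mean of $p^2$. Fix $n\ge1$ such that $G_n=\frac1{2\pi}\int_0^{2\pi}Ge^{-int}dt\ne0$, and put $k=(n/2)^{1/2}$. Constants $C$ depend only on $G$.

The local theory based on Strichartz estimates \cite{Caz,CS} applies to any bounded $G$. It gives well-posedness in $H^1$, uniqueness in $L^\infty_tH^1$, conservation of the power, persistence of $H^2$ regularity, and continuation as long as the $H^1$ norm is bounded. We work with radial solutions.

Let $Q$ be the unique positive radial solution of $\Delta Q-Q+Q^3=0$ in $H^1$ \cite{Kwong}. We write $Q_\lambda(x)=\lambda^{-1}Q(x/\lambda)$, $M(f)=\|f\|_2^2$ and
\[
M_c=M(Q)=\|\nabla Q\|_2^2=\tfrac12\|Q\|_4^4,\qquad \Gamma=\sigma^2\int Q^2\,|\nabla (Q^2)|^2\,dx .
\]
We use the real scalar product $\langle f_1,f_2\rangle=\mathrm{Re}\int f_1\bar f_2$. The \emph{spectrum} of a function is the support of its Fourier transform. Let $P_{\le K}=1-P_{>K}$ be the Fourier multiplier with symbol $\chi_0(|\xi|/K)$, where $\chi_0$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. Since $|x|^{\pm1}$ are $A_2$ weights, $P_{\le K}$ and $K^{-2}\Delta P_{\le K}$ are bounded on $L^2(|x|^{\pm1}dx)$ uniformly in $K$. For radial $f$ we have \cite{Strauss}
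\begin{equation}\label{strauss}
|x|^{1/2}|f(x)|\le C\,s(f),\qquad s(f)=(\|f\|_2\|\nabla f\|_2)^{1/2}.
\end{equation}
The same bound holds for $|x|^{1/2}|\nabla f|$ if the spectrum of $f$ lies in a fixed ball.

\subsection{The potential well}

Define the width and the effective energy of $f\ne0$ by
\[
\lambda(f)=\frac{\|\nabla Q\|_2}{\|\nabla f\|_2},\qquad
\cE(f)=E_0(f)+\Gamma\lambda(f)^{-6},\qquad E_0(f)=\|\nabla f\|_2^2-\tfrac12\|f\|_4^4 .
\]
The sharp inequality $\frac12\|f\|_4^4\le M(f)\|\nabla f\|_2^2/M_c$ of Ref.~\cite{W83} gives
\begin{equation}\label{GN}
\cE(f)\ge\Gamma\lambda(f)^{-6}-(M(f)-M_c)\lambda(f)^{-2}.
\end{equation}

\begin{lemma}\label{well}
Let $\ell$ be large and $\epsilon>0$ small. If $f\in H^1$ is radial,
$|M(f)-M_c-3\Gamma\ell^{-4}|\le\epsilon\ell^{-4}$ and $\cE(f)\le(-2\Gamma+\epsilon)\ell^{-6}$, then $|\lambda(f)/\ell-1|\le C\epsilon^{1/2}$. Moreover, for some $\gamma\in\R$,
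\[
\|f-e^{i\gamma}Q_{\lambda(f)}\|_2+\ell\,\|\nabla(f-e^{i\gamma}Q_{\lambda(f)})\|_2\le C\ell^{-2}.
\]
\end{lemma}

\begin{proof}
With $y=\ell^2/\lambda(f)^2$, Eq.~\eqref{GN} gives $\Gamma(y-1)^2(y+2)\le\epsilon(1+y)$. This proves the first claim.

The second is standard. We have $E_0(f)<0$, hence $0<M(f)-M_c\le C\ell^{-4}$. By radial compactness and the uniqueness of the optimizer in the sharp inequality, $f$ is close to $Q$ in $H^1$ after a dilation and a phase rotation. Adjusting these two parameters, we write the rescaled function as $Q+e$, $e=e_1+ie_2$, with $e_1\perp Q+x\cdot\nabla Q$ and $e_2\perp Q$. The bound on the power gives $|\langle e_1,Q\rangle|\le C\ell^{-4}+\|e\|_2^2$. The Hessian of $E_0+M$ at its critical point $Q$ is coercive in $H^1$ on radial functions that satisfy these orthogonality conditions and $e_1\perp Q$ \cite{W85,Kwong}. Since $(E_0+M)(Q+e)-(E_0+M)(Q)\le C\ell^{-4}$, we obtain $\|e\|_{H^1}\le C\ell^{-2}$. In particular the dilation parameter equals $\lambda(f)(1+O(\ell^{-2}))$.
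\end{proof}

\subsection{The modified energy}

Fix $N\le1$ and put $\chi=P_{\le N}$, $b=P_{\le2N}$, so that $b\chi=\chi$. Let $\cB$ be the space of radial $L^2$ functions with spectrum in $|\xi|\le4N$. For functionals on $\cB$, define the gradient by $dX(z)[\zeta]=2\langle X'(z),\zeta\rangle$ and the Poisson bracket by $\{X,Y\}=2\langle X',-iY'\rangle$. Set
\begin{gather*}
A=\|\nabla z\|_2^2,\qquad U=-\tfrac12\|\chi z\|_4^4,\qquad E=A+U,\qquad H(t)=E+h(t)U,\\
B=\{A,U\},\qquad S=\{B,U\}.
\end{gather*}

\begin{lemma}\label{nf}
There are functionals $\cH_j(t,z)$, $j\ge1$, Lipschitz and $2\pi$-periodic in $t$, such that $\partial_t\cH_{j+1}+\{\cH_j,H\}=0$ and
\begin{equation}\label{first}
\cH_1=E,\qquad \cH_2=-pB,\qquad \cH_3=q\{B,E\}+\tfrac12(p^2+\sigma^2)S .
\end{equation}
For $z,\zeta\in\cB$ of norm at most $2\|Q\|_2$,
\begin{align*}
|\cH_j(z)|+\|\cH_j'(z)\|_2&\le(CjN^2)^j,\\
\||x|^{-1/2}(\cH_j'(z)-\cH_j'(\zeta))\|_2&\le(CjN^2)^j\,\||x|^{-1/2}(z-\zeta)\|_2 .
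\end{align*}
The last bound also holds without the weights. If $z$ has spectrum in $|\xi|\le K$, then $\cH_j'(z)$ has spectrum in $|\xi|\le(2j+1)K$. The same bounds hold for any nested bracket of $j$ letters $A,U$.
\end{lemma}

\begin{proof}
Treat $A,U$ first as noncommuting symbols. Let the formal series $\Phi$ solve $\dot\Phi=H\Phi$, $\Phi(0)=1$, and let $\cH_j$ be the part of degree $j$ of
\[
(2\pi)^{-1}\,\Phi(t)\,\log\Phi(2\pi)\,\Phi(t)^{-1}.
\]
This series is periodic, starts with $E$, and its time derivative is its commutator $[H,\cdot\,]$. It is a Lie series by Magnus' theorem \cite{Magnus}. If both symbols are multiplied by a small constant, all the series converge in the $\ell^1$ norm of the coefficients. So the coefficients of $\cH_j$ have $\ell^1$ norm at most $C^j$. By the Dynkin--Specht--Wever lemma \cite{Reut}, $\cH_j$ is a combination of nested brackets with the same bound. We now replace commutators by Poisson brackets.

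To obtain Eq.~\eqref{first} we work in the free Lie algebra. The recursion gives $\cH_2=(c_1-p)B$, and the periodicity of $\cH_3$ forces $c_1=0$. Then $\cH_3=(q+c_2)\{B,E\}+(p^2/2+c_3)S$. The Jacobi identity gives $\{\{B,E\},U\}=\{S,E\}$, and the mean of $qh$ is $-\sigma^2$. Hence the mean of $\{\cH_3,H\}$ is
\[
c_2\{\{B,E\},E\}+(c_3-\sigma^2/2)\{S,E\}.
\]
It must vanish, and the two brackets are independent, so $c_2=0$ and $c_3=\sigma^2/2$.

The Hamiltonian field of a nested bracket is an iterated commutator of the fields $i\Delta z$ and $i\chi\cN(\chi z)$. It is a sum of at most $C^jj!$ monomials. Each is built from at most $2j+1$ copies of $z,\bar z$ by $j$ operations, and each operation is either $\Delta$ or a cubic product with cutoffs. An operation costs a factor $CN^2$, in $L^2$ and in $L^2(|x|^{-1}dx)$. For a product, this follows by estimating two factors with Bernstein's inequality $\|\zeta\|_\infty\le CN\|\zeta\|_2$. All the assertions follow.
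\end{proof}

\subsection{Local smoothing}

\begin{lemma}\label{smooth}
Let $I\ni t_0$ be an interval of length at most $T$, with $T\ge2$. Let $0<K\le k$ and $\varkappa=(K^{-1}\log T)^{1/2}$. Suppose that $y_0$ and $F(t)$ have spectrum in $|\xi|\ge K$, and put $Y=\int_{t_0}^te^{i(t-t')\Delta}F\,dt'$. Then, with norms over $I\times\R^2$,
\begin{align*}
\||x|^{-1/2}e^{it\Delta}y_0\|_{L^2}&\le C\varkappa\|y_0\|_2,\\
\|Y\|_{L^\infty_tL^2}+\varkappa^{-1}\||x|^{-1/2}Y\|_{L^2}&\le C\min\big(\|F\|_{L^1_tL^2},\ \varkappa\||x|^{1/2}F\|_{L^2}\big).
\end{align*}
\end{lemma}

\begin{proof}
Split the frequencies into smooth dyadic pieces $\Pi$ on which $|\xi|$ and one of $|\xi_1|,|\xi_2|$, say $|\xi_1|$, are comparable to $\mu$. Put $X=L^\infty_{x_1}L^2_{t,x_2}$ and $X_*=L^1_{x_1}L^2_{t,x_2}$. The one-dimensional smoothing estimates \cite{KPV}, after a Fourier transform in $x_2$, give
\[
\mu^{1/2}\|\Pi e^{it\Delta}y_0\|_X\le C\|y_0\|_2,\qquad \mu\|\Pi Y\|_X\le C\|F\|_{X_*}.
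\]
Let $\|y\|_{\mathcal X}=\|y\|_{L^\infty_tL^2}+\mu^{1/2}\|y\|_X$. By Minkowski's inequality and duality, $F\mapsto\Pi Y$ maps the predual $\mathcal X_*=L^1_tL^2+\mu^{1/2}X_*$ boundedly to $\mathcal X$. We claim that
\begin{equation}\label{emb}
\||x|^{-1/2}\Pi y\|_{L^2}^2\le C\mu^{-1}\log(2+T\mu^2)\,\|y\|_{\mathcal X}^2 .
\end{equation}
The disc $|x|\le1/\mu$ contributes at most $C\|y\|_X^2$, by Bernstein's inequality in $x_2$. Each dyadic annulus between $1/\mu$ and $T\mu$ contributes at most the same amount. The region $|x|\ge T\mu$ contributes at most $C\mu^{-1}\|y\|^2_{L^\infty_tL^2}$. This proves Eq.~\eqref{emb}.

By duality, $\|\Pi F\|_{\mathcal X_*}^2\le C\mu^{-1}\log(2+T\mu^2)\||x|^{1/2}F\|_{L^2}^2$. We combine these bounds, using slightly enlarged copies of $\Pi$, and sum over $\mu\ge K/2$ by the triangle inequality. The bound $\|Y\|_{L^\infty_tL^2}\le\|F\|_{L^1_tL^2}$ needs no decomposition.
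\end{proof}

\subsection{The beams}

Fix $\rho\in C_c^\infty((k^2/4,4k^2))$ with $\rho(k^2)=1$. To a compactly supported Lipschitz function $c(t)$ we associate the free wave
\[
W[c](t,x)=\frac1{2\pi}\int\rho(\nu)\,\tilde c(\nu-k^2)\,e^{-it\nu}J_0(\nu^{1/2}|x|)\,d\nu,\qquad
\tilde c(\omega)=\int c(t)e^{i\omega t}dt,
\]
where $J_0$ is the Bessel function. Its spectrum lies in $k/2\le|\xi|\le2k$. We have $|J_0(r)|+|J_0'(r)|\le C\langle r\rangle^{-1/2}$, where $\langle r\rangle=(1+r^2)^{1/2}$. Plancherel's theorem therefore gives
\begin{gather}
\|W[c](t)\|_{H^2}\le C\|c\|_2,\qquad \|W[c](\cdot,x)\|_{L^2_t}\le C\langle x\rangle^{-1/2}\|c\|_2,\label{W1}\\
\|W[c](\cdot,x)-c\,e^{-ik^2t}J_0(k|x|)\|_{L^2_t}\le C\langle x\rangle^{1/2}\|\dot c\|_2 .\label{W2}
\end{gather}
We also have $W[c]=\int c(t')e^{-ik^2t'}e^{i(t-t')\Delta}\psi\,dt'$, where $\psi$ is a Schwartz function with spectrum in the same annulus. If $t$ is at distance $d\ge1$ from the support of $c$, the dispersive estimate and nonstationary phase give
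\begin{equation}\label{W3}
|W[c]|+|\nabla W[c]|\le C\|c\|_1\,d^{-1}\min(1,\langle x\rangle/d)^{1/2}.
\end{equation}

\section{Stabilization of solitons}\label{stab}

\subsection{How long can a stabilized soliton live?}

\begin{theorem}\label{main}
Let $G$ be real, bounded, measurable, $2\pi$-periodic, of mean one and not almost everywhere constant. There is $L_*$ with the following property. Let $L_0\ge L_*$ and $L_m=2^mL_0$. Choose any $T_m\in2\pi\mathbb N$ with
\begin{equation}\label{Tm}
L_m^{100}\le T_m\le\exp(10^{-4}\log^2L_m),
\end{equation}
and put $t_0=0$, $t_{m+1}=t_m+T_m$. Then Eq.~\eqref{nls} has a radial solution $u\in C([0,\infty);H^1)$, and there are $u_+$ with $\|u_+\|_{H^1}\le CL_0^{-3/2}$ and real functions $\lambda(t),\gamma(t)$, such that
\begin{gather}
L_m/2\le\lambda(t)\le3L_m\qquad\text{for } t_m\le t\le t_{m+1},\label{T1}\\
\|u(t)-e^{it\Delta}u_+-e^{i\gamma(t)}Q_{\lambda(t)}\|_{H^1}\le C\lambda(t)^{-7/4},\label{T2}\\
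\|u(t)-e^{it\Delta}u_+\|_2^2=M_c+3\Gamma\lambda(t)^{-4}\big(1+O(\lambda(t)^{-1/200})\big)\label{T3}
\end{gather}
for all $t\ge0$.
\end{theorem}

With the largest $T_m$ allowed by Eq.~\eqref{Tm}, the width satisfies
\[
\lambda(t)\asymp\exp\big(100\sqrt{\log(t+T_0)}\big),
\]
where $\asymp$ means comparable up to constants. For $0<\alpha\le1/100$ and $L_0$ large, the choice $T_m\asymp L_m^{1/\alpha}$ gives $\lambda(t)\asymp(t+T_0)^\alpha$. None of these solutions scatters, because the power of a free wave in a ball of radius $o(t)$ tends to zero. The error in Eq.~\eqref{T2} is also small compared with $\|\nabla Q_\lambda\|_2\asymp\lambda^{-1}$.

\subsection{Stages and feedback}\label{setup}

We translate time by less than a period so that $p(0)=0$. Since $\bar u(-t)$ solves Eq.~\eqref{nls} with coefficient $G(-t)$, it suffices to construct the solution on $(-\infty,0]$. In this direction the beams add power to the soliton. During the \emph{stage} $I_m=[-t_{m+1},-t_m]$ its width decreases from $2L_m$ to $L_m$.

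Fix $\theta=1/20$ and $\eta=1/50$. We call a radial $v\in H^1$ \emph{$L$-admissible} if, with $N=L^{\theta-1}$ and $f=P_{\le N}v$,
\begin{equation}\label{adm}
\begin{gathered}
\|P_{>N/8}v\|_{H^1}\le L^{-2-3\theta/2},\qquad |M(f)-M_c-3\Gamma L^{-4}|\le L^{-4-2\eta},\\
\cE(f)\le-2\Gamma L^{-6}+L^{-6-\eta}.
\end{gathered}
\end{equation}
For large $L$ the function $v^L=(1+3\Gamma L^{-4}/M_c)^{1/2}Q_L$ is $L$-admissible, because it is a Schwartz function of scale $L$ and $\cE(v^L)=-2\Gamma L^{-6}+O(L^{-10})$.

In stage $m$ we write $L=L_m$, $T=T_m$, $N=L^{\theta-1}$ and $\tau=L^{40}$. The \emph{window} is the interval of length $\tau$ centered at the midpoint $t_c$ of $I_m$. Fix a real $\beta_0\in C_c^\infty((-\frac12,\frac12))$ with $\int\beta_0^2=45\Gamma/16$, and put
\[
\beta(t)=L^{-2}\tau^{-1/2}\beta_0\Big(\frac{t-t_c}\tau\Big),\qquad
\delta(t)=3\Gamma(2L)^{-4}+\int_{-\infty}^t\beta^2,\qquad \ell(t)=\Big(\frac{3\Gamma}{\delta(t)}\Big)^{1/4}.
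\]
Thus $\delta$ is the desired excess power, and the desired width $\ell$ decreases from $2L$ to $L$ within the window. Let $\mathcal C_m$ be the compact convex set of Lipschitz functions supported in the window with
\[
|c|\le C_1L^{-3/2}\tau^{-1/2},\qquad |\dot c|\le C_1L^{-3}\tau^{-1/2}.
\]

Fix a number $m_*$. For $(c_0,\dots,c_{m_*})\in\prod_{m\le m_*}\mathcal C_m$, let $u$ solve Eq.~\eqref{nls} forward in time, with
\[
v:=u-\sum_{m\le m_*}W[c_m]\quad\text{equal to } v^{L_{m_*+1}}\text{ at time }-t_{m_*+1}.
\]
The datum is in $H^2$. In stage $m$ put $z=bv$, and let $\mathcal O$ be the set of elements of $\cB$ whose $L^2$ distance to $\{e^{i\gamma}Q_\lambda: \gamma\in\R,\ L/2\le\lambda\le3L\}$ is at most $L^{-3/2}$. Let $\Psi$ be a continuous function on $\cB$ such that $|\Psi|\le2L^{1/2}$ and
\[
\Psi(z)=\lambda(z)^{1/2}\,z(0)/|z(0)|\quad\text{on }\mathcal O,
\]
where $z(0)$ is the value at $x=0$. Let $\Theta(t)=\vartheta(\sup_{t'\le t}\|u(t')\|_{H^1})$, where $\vartheta$ is continuous, takes values in $[0,1]$, equals $1$ up to $\|Q\|_2+1$ and vanishes beyond $\|Q\|_2+2$. After a blow-up time we set $\Theta\Psi=0$. We impose the feedback law
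\begin{equation}\label{feed}
c_m(t)=\kappa\,\beta(t)\,L^{-3/2}\int_{t-L^{3/2}}^t\Theta(t')\Psi(z(t'))\,dt',
\end{equation}
where
\[
\kappa^2=\frac{-i}{2\kappa_0G_n},\qquad \kappa_0=\frac2k\int_0^\infty Q(r)^2dr .
\]
For a suitable $C_1$, the right-hand side of Eq.~\eqref{feed} always belongs to $\mathcal C_m$. Its integrand depends continuously on $(c_0,\dots,c_{m_*})$ at each $t'$, by continuous dependence and because $\Theta$ vanishes before any blow-up. By dominated convergence and Schauder's theorem, Eq.~\eqref{feed} has a simultaneous solution for all $m\le m_*$. We fix one.

\subsection{Evolution during one stage}

\begin{proposition}\label{stage}
Let $L_0$ be large, independently of $m_*$, and write $I_m=[t_-,t_+]$. Suppose that $\|u\|_{H^1}\le\|Q\|_2+1$ up to time $t_-$ and that $v(t_-)$ is $2L$-admissible. Then $u$ exists on $I_m$ with the same bound, and $v(t_+)$ is $L$-admissible. For each $t\in I_m$ there are $\lambda,\gamma$ with
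\begin{equation}\label{concl1}
\|v-e^{i\gamma}Q_\lambda\|_{H^1}\le L^{-7/4},\qquad |\lambda/\ell-1|+L^4|M(v)-M_c-\delta|\le L^{-1/200}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof $\lesssim$ and $O(\cdot)$ allow factors $C(\log L)^C$; in particular $\log T\lesssim1$. We argue by continuity on an interval $I=[t_-,t_*]\subset I_m$ on which
\begin{equation}\label{boot}
\|P_{>N/8}v\|_{H^1}\le L^{-2},\qquad z\in\mathcal O .
\end{equation}
By Lemma~\ref{well}, these conditions hold with room to spare at $t_-$. They imply $\|\nabla v\|_2\lesssim L^{-1}$ and $\|u\|_{H^1}\le\|Q\|_2+1$, so $\Theta=1$ on $I$. We shall use the norms
\[
\|\varphi\|_\pm=\||x|^{\pm1/2}\varphi\|_{L^2(I\times\R^2)}+\||x|^{\pm1/2}\nabla\varphi\|_{L^2(I\times\R^2)} .
\]

\medskip\noindent\emph{Step 1. Preliminary bounds.}
Write $c=c_m$, $w=W[c]$ and $\tilde w=\sum_{j\ne m}W[c_j]$, so that $u=v+w+\tilde w$. We have $\|c\|_2\lesssim L^{-3/2}$ and $\|\dot c\|_2\lesssim L^{-3}$. By Eq.~\eqref{W1} and Lemma~\ref{smooth},
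\begin{equation}\label{basic}
s(v)\lesssim L^{-1/2},\qquad s(w)\lesssim L^{-3/2},\qquad \|w\|_-\lesssim L^{-3/2}.
\end{equation}

The other beams are negligible. We have $\|c_j\|_1\le CL_j^{20}$. The $j$th window is at distance at least $T_j/3$ from $I_m$ if $j>m$, and at least $T_{m-1}/3$ if $j<m$. So Eqs.~\eqref{W3} and \eqref{Tm} give
\[
\|\tilde w\|_{(L^2_t\cap L^\infty_t)W^{1,\infty}}+\|\langle x\rangle^{-1/2}\tilde w\|_{L^1_tL^\infty}\lesssim L^{-30},
\]
and $\|\tilde w\|_{H^1}\le CL_0^{-3/2}$. Let $\tilde R=\cN(u)-\cN(v+w)=\tilde R_1+\tilde R_2$, where $\tilde R_1$ is the part linear in $\tilde w$. H\"older's inequality and Eq.~\eqref{strauss} yield
\begin{equation}\label{other}
\|\tilde R_1\|_++\|\tilde R_2\|_{L^1_tH^1}+\|\tilde R\|_{(L^1_t\cap L^\infty_t)L^2}\lesssim L^{-30}.
\end{equation}

The equation for $v$ is $iv_t+\Delta v+G\cN(u)=0$. Since $\|v+w\|_6^3\lesssim L^{-2}$, it gives $\|z_t\|_2\lesssim N^2$. Put $\lambda=\lambda(z)$ and $e^{i\gamma}=z(0)/|z(0)|$. From Eq.~\eqref{boot} and Bernstein's inequality,
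\begin{equation}\label{mod}
\lambda\asymp L,\qquad\|z-e^{i\gamma}Q_\lambda\|_2\lesssim L^{-7/5},\qquad |\dot\lambda|/\lambda+|\dot\gamma|\lesssim LN^3=L^{-2+3\theta}.
\end{equation}
Hence Eq.~\eqref{feed} gives
\begin{equation}\label{capp}
c=\kappa\beta\lambda^{1/2}e^{i\gamma}\big(1+O(L^{-1/3})\big)\quad\text{on } I.
\end{equation}

Let $r=\lceil\log L\rceil$ and $\cH=\sum_{j\le r}\cH_j$. By Lemma~\ref{nf},
\begin{equation}\label{rem}
T\,|\partial_t\cH+\{\cH,H\}|=T\,|\{\cH_r,H\}|\le T L^{-r}\le L^{-10}.
\end{equation}
On $Q_\lambda$ the cutoffs can be removed with errors smaller than any power of $L$. Without them, the flow of $U$ is $z\mapsto e^{it|z|^2}z$, and $S$ is the second derivative of $A$ along this flow, so $S=2\int|z|^2|\nabla|z|^2|^2$. Also $\{B,E\}$ vanishes at $Q_\lambda$, because the flow of $E$ only rotates its phase. Lemma~\ref{nf} and Eq.~\eqref{mod} now give
\begin{gather}
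\sigma^2S=2\Gamma\lambda^{-6}+O(L^{-7}),\qquad \{B,E\}=O(L^{-7}),\qquad \sum_{4\le j\le r}\cH_j=O(L^{-7}),\label{eval}\\
\|\cH'(z)+\lambda^{-2}z\|_2\lesssim N^4+N^2L^{-7/5}\lesssim L^{-33/10}.\label{grad}
\end{gather}

\medskip\noindent\emph{Step 2. High frequencies.}
Put $K_j=8^{-j}N$ and $Z_j=\|P_{>K_j}v\|_-$. These norms are finite because $v\in C(I;H^2)$. Let $J$ be the largest integer with $8^J\le L^{\theta/2}$. For $j<J$, admissibility at $t_-$ and Lemma~\ref{well} give
\[
\|P_{>K_j}v(t_-)\|_{H^1}\lesssim L^{-3}K_j^{-1}=8^jL^{-2-\theta}.
\]
With $f=P_{\le K_{j+1}}v$ and $y=v-f$, write
\[
\cN(u)=\cN(f)+D\cN(f)w+R+\tilde R .
\]
The first term is annihilated by $P_{>K_j}$. The second has spectrum in $|\xi|\ge k/4$. Every monomial in $R$ contains either a factor $y$ or two factors $w$. We place one such factor in $\|\cdot\|_-$, choosing a differentiated $y$ when there is one, and bound the others by Eqs.~\eqref{strauss} and \eqref{basic}. This gives
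\[
\|D\cN(f)w\|_+\lesssim L^{-5/2},\qquad \|R\|_+\lesssim L^{-1}Z_{j+1}+L^{-7/2}.
\]
Apply Lemma~\ref{smooth} to $P_{>K_j}v$ and its gradient, with $K=k/4$ for the term $D\cN(f)w$ and $K=K_j$ for the rest. Using Eq.~\eqref{other} we get, uniformly in $j<J$,
\[
Z_j\lesssim K_j^{-1/2}8^jL^{-2-\theta}+K_j^{-1}(L^{-1}Z_{j+1}+L^{-7/2})+L^{-5/2}.
\]
Since $K_jL\ge L^{\theta/2}$, for large $L$ this implies
\begin{equation}\label{rec}
Z_j\le C(\log L)^C\,8^{2j}L^{-3/2-3\theta/2}+L^{-\theta/3}Z_{j+1}.
\end{equation}

At the last level, Hardy's inequality applied to the frequencies below $2N$ gives $Z_J\lesssim T^{1/2}+Z_0$. Let $j_0$ be the least integer with $8^{j_0}\ge8(2r+1)$, so that $8^{j_0}\lesssim1$. Because $\theta^2/(6\log8)>2\cdot10^{-4}$, Eq.~\eqref{Tm} gives $L^{-\theta(J-j_0)/3}T^{1/2}\le L^{-2}$. We iterate Eq.~\eqref{rec}, first from $j=0$ in order to absorb $Z_0$, and obtain
\begin{equation}\label{Z}
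Z_j\lesssim L^{-3/2-3\theta/2},\qquad 0\le j\le j_0 .
\end{equation}
The $L^\infty_tL^2$ part of Lemma~\ref{smooth}, at level $j=1$, then gives
\begin{equation}\label{high}
\|P_{>N/8}v(t)\|_{H^1}\le(2L)^{-2-3\theta/2}+O(L^{-2-2\theta})\le L^{-2-3\theta/2}.
\end{equation}

We record a consequence. Suppose that $\|P_{>N_0/8}v\|_2\le L^{-2-3\theta/2}$ for some $N_0\in[N/2,N]$. As $N'$ ranges over $[N_0,2N]$, the power of $P_{\le N'}v$ varies by $O(L^{-4-3\theta})$. The quantities $\|\nabla P_{\le N'}v\|_2^2$ and $\|P_{\le N'}v\|_4^4$ vary by $O(N^2L^{-4-3\theta})=O(L^{-6-\theta})$. For the quartic term, expand around $P_{\le N_0/8}v$: the linear term does not depend on $N'$, and the others are bounded by Bernstein's inequality. We may therefore change the cutoff with these errors. This applies on $I$ with $N_0=N$, and at $t_-$ with $N_0=(2L)^{\theta-1}$. In particular, since $p=0$ on $2\pi\mathbb Z$, Eqs.~\eqref{first} and \eqref{eval} give
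\begin{equation}\label{strobe}
\cH(t,z)=\cE(z)+O(L^{-6-\theta}),\qquad t\in I\cap2\pi\mathbb Z .
\end{equation}

\medskip\noindent\emph{Step 3. Balance of power and energy.}
The function $z$ satisfies
\[
z_t=-iH'(z)+iF,\qquad F=G\,b\,[\cN(u)-\chi\cN(\chi v)].
\]
From now on $f=P_{\le K_{j_0}}v$ and $y=v-f$. We have $\chi\cN(f)=\cN(f)$ and $b\,D\cN(f)w=0$. Hence $F=Gb(F_1+F_2+F_3+\tilde R)$, where
\[
F_1=D\cN(f)y-\chi D\cN(f)\chi y,\qquad F_2=2|w|^2f+w^2\bar f .
\]
Apart from $\cN(w)$, each monomial of $F_3$ contains a factor $y$ and a second factor $y$ or $w$, possibly with cutoffs $\chi$. If $\varphi(t)$ is radial and $s(\varphi(t))\le s_0$, then Eqs.~\eqref{strauss}, \eqref{basic} and \eqref{Z} give
\begin{equation}\label{test}
\int_I|\langle F_2,\varphi\rangle|\,dt\lesssim s_0L^{-7/2},\qquad
\int_I|\langle F_3,\varphi\rangle|\,dt\lesssim s_0L^{-7/2-3\theta/2}.
\end{equation}

The spectrum of $F_1$ lies in $|\xi|\ge N/2$, while those of $f$ and $\cH'(f)$ lie in $|\xi|\le N/4$ by the choice of $j_0$. When $ibF_1$ is paired with $z$ or $\cH'(z)$, we may thus subtract $f$ or $\cH'(f)$. We have $z-f=by$ and $\||x|^{1/2}F_1\|_{L^2}\lesssim L^{-1}Z_{j_0}$. So Lemma~\ref{nf} gives
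\begin{equation}\label{F1}
\begin{aligned}
\int_I|\langle ibF_1,z\rangle|\,dt&\lesssim L^{-1}Z_{j_0}^2\lesssim L^{-4-3\theta},\\
\int_I|\langle ibF_1,\cH'(z)\rangle|\,dt&\lesssim N^2L^{-1}Z_{j_0}^2\lesssim L^{-6-\theta}.
\end{aligned}
\end{equation}

Now $\frac d{dt}M(z)=2\langle iF,z\rangle$. By Eqs.~\eqref{other}, \eqref{test} and \eqref{F1}, only $F_2$ matters, up to errors $O(L^{-4-\theta})$ in $L^1(I)$. In $2G\langle iF_2,bz\rangle$ we replace $f$ and $bz$ by $e^{i\gamma}Q_\lambda$. The differences satisfy $s(\cdot)\lesssim L^{-9/5}$, so this costs $O(L^{-5})$ in $L^1(I)$ and leaves
\[
2\,\mathrm{Re}\Big(iGe^{-2i\gamma}\int w^2Q_\lambda^2\,dx\Big).
\]
By Eqs.~\eqref{W1} and \eqref{W2}, and since $2k^2=n$,
\[
\|w^2-c^2e^{-int}J_0(k|x|)^2\|_{L^1_t}\lesssim L^{-9/2}\quad\text{uniformly in }x.
\]
Moreover $\sup_tQ_{\lambda(t)}^2$ has bounded integral. The expansion $J_0(\mu)^2=(1+\sin2\mu)/(\pi\mu)+O(\mu^{-1}\langle\mu\rangle^{-1})$ gives
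\[
\int J_0(k|x|)^2Q_\lambda^2\,dx=\kappa_0\lambda^{-1}+O(L^{-2}).
\]
Inserting Eq.~\eqref{capp} and the value of $\kappa^2$, we arrive at
\begin{equation}\label{mass}
\frac d{dt}M(z)=\dot\delta\,\varpi+e_1,\qquad \varpi(t)=\mathrm{Re}\frac{G(t)e^{-int}}{G_n},\qquad \|e_1\|_{L^1(I)}\lesssim L^{-4-\theta}.
\end{equation}
The periodic function $\varpi$ has mean one. An integration by parts and admissibility at $t_-$ give
\begin{equation}\label{mass2}
|M(z)-M_c-\delta|\le(2L)^{-4-2\eta}+O(L^{-4-\theta}).
\end{equation}

For the modified energy we write
\[
\frac{d\cH}{dt}=\partial_t\cH+\{\cH,H\}+2\langle iF,\cH'(z)+\lambda^{-2}z\rangle-\lambda^{-2}\frac d{dt}M(z).
\]
By Eq.~\eqref{grad}, $s(\cH'(z)+\lambda^{-2}z)\lesssim L^{-37/10}$. Equations \eqref{other}, \eqref{rem}, \eqref{test}, \eqref{F1} and \eqref{mass} therefore give
\begin{equation}\label{energy}
\frac{d\cH}{dt}=-\lambda^{-2}\dot\delta\,\varpi+e_2,\qquad \|e_2\|_{L^1(I)}\lesssim L^{-6-\theta}.
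\end{equation}

\medskip\noindent\emph{Step 4. The averaged virial inequality.}
We also have $z_t=i(\Delta z+G\cN(z))+i\tilde F$, with $\tilde F=G(b\cN(u)-\cN(z))$. Both $F$ and $\tilde F$ are $O(1)$ in $L^2(I\times\R^2)$. To see this, subtract $\cN(f)$ from each cubic term. Apart from $\tilde R$, the differences are $O(1)$ in $L^2(|x|\,dx\,dt)$ by Eqs.~\eqref{basic} and \eqref{Z}. The dual Hardy inequality $\|P_{\le12N}\varphi\|_2\le C\||x|^{1/2}\varphi\|_2$ then applies.

Let $R_0=L^8$. Choose a radial $a(x)$, equal to $|x|^2/2$ for $|x|\le R_0$, whose Hessian is at most the identity and whose derivatives of order $j=1,\dots,4$ are bounded by $CR_0^{2-j}$. Put $V=\mathrm{Im}\int\bar z\,\nabla a\cdot\nabla z$. Then $V=O(R_0)$, and $\int_{|x|>R_0}|z|^4\lesssim L^{-9}$ by Eq.~\eqref{strauss}. The localized virial identity and a change of cutoff give
\begin{equation}\label{vir}
\begin{aligned}
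\dot V&\le2\|\nabla z\|_2^2-G\|z\|_4^4+O(L^{-9}+R_0\|\tilde F\|_2)\\
&=2H(t,z)+O(L^{-6-\theta}+R_0\|\tilde F\|_2).
\end{aligned}
\end{equation}

Introduce the weight $\phi=\ell^6\dot\delta/(2\delta)$. It is supported in the window, $0\le\phi\lesssim L^6\tau^{-1}$ and $|\dot\phi|\lesssim L^6\tau^{-2}$. Write $X\simeq Y$ if $|\int_{t_-}^t\phi\,(X-Y)\,dt'|\lesssim L^{-\theta}$ for all $t\in I$. The following terms are $\simeq0$:
\begin{itemize}
\item terms of size $L^{-6-\theta}$;
\item terms of size $R_0(\|F\|_2+\|\tilde F\|_2)$, by the Cauchy--Schwarz inequality, since $R_0L^6\tau^{-1/2}=L^{-6}$;
\item time derivatives of quantities of size $R_0$, by integration by parts;
\item products of a bounded periodic function of zero mean with $\lambda^{-6}$ or $\delta\lambda^{-2}$, by integration by parts and Eq.~\eqref{mod}.
\end{itemize}
Using these rules and Eq.~\eqref{eval}, we compute
\begin{align*}
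hU&=\tfrac d{dt}(pU)-p\tfrac d{dt}U\simeq-p\{U,H\}=pB,\\
pB&=\tfrac d{dt}(qB)-q\tfrac d{dt}B\simeq-q\{B,E\}-qhS\simeq\sigma^2S,\\
E&\simeq\cH+pB-\tfrac12(p^2+\sigma^2)S\simeq\cH .
\end{align*}
Thus $H=E+hU\simeq\cH+2\Gamma\lambda^{-6}$. Since $\phi\ge0$, Eq.~\eqref{vir} gives
\begin{equation}\label{avir}
\int_{t_-}^t\phi\,(\cH+2\Gamma\lambda^{-6})\,dt'\ge-O(L^{-\theta}).
\end{equation}

\medskip\noindent\emph{Step 5. The soliton stays at the bottom of the well.}
By Eqs.~\eqref{GN}, \eqref{strobe} and \eqref{mass2}, and because $2\eta<\theta$,
\begin{equation}\label{lower}
\delta\lambda^{-2}\ge\Gamma\lambda^{-6}-\cH-O(L^{-6-2\eta})
\end{equation}
on $I\cap2\pi\mathbb Z$. The inequality extends to all of $I$, since by Eqs.~\eqref{mod} and \eqref{energy} each term varies by $O(L^{-6-\theta})$ during one period. Equation \eqref{energy} and the definition of $\ell$ give
\[
\frac d{dt}(\ell^6\cH)=-\phi\,(2\delta\lambda^{-2}\varpi+3\cH)+\ell^6e_2 .
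\]
We have $\delta\lambda^{-2}\varpi\simeq\delta\lambda^{-2}$. By Eq.~\eqref{lower}, $2\delta\lambda^{-2}+3\cH\ge\cH+2\Gamma\lambda^{-6}-O(L^{-6-2\eta})$. So Eq.~\eqref{avir} shows that $\ell^6\cH$ increases by at most $O(L^{-2\eta})$. Together with admissibility at $t_-$ and Eq.~\eqref{strobe}, this yields
\begin{equation}\label{upper}
\ell^6\cE(z)\le-2\Gamma+(2L)^{-\eta}+O(L^{-2\eta}),\qquad t\in I\cap2\pi\mathbb Z .
\end{equation}

At these times Lemma~\ref{well} applies to $z$, with $\epsilon\lesssim L^{-\eta}$. It places $z$ within $O(L^{-2})$ of a Townes soliton of width $\ell\,(1+O(L^{-\eta/2}))$. During one period $z$ moves by $O(N^2)=O(L^{-19/10})$. Together with Eq.~\eqref{high}, this strictly improves Eq.~\eqref{boot}. Hence we may take $I=I_m$, and Eq.~\eqref{concl1} follows. Finally, Eqs.~\eqref{high}, \eqref{mass2} and \eqref{upper} at $t_+$, with a change of cutoff from $2N$ to $N$, give the three conditions \eqref{adm} when $L$ is large.
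\end{proof}

\subsection{Passage to infinite time}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{stage} successively for $m=m_*,m_*-1,\dots,0$. We obtain a solution $u^{m_*}$ on $[-t_{m_*+1},0]$ that is bounded in $H^1$ uniformly in $m_*$ and satisfies Eq.~\eqref{concl1} in every stage.

Let $m_*\to\infty$ along a subsequence for which each $c_m$ converges uniformly. By Eq.~\eqref{W1} and the bound $\|c_m\|_2\le CL_m^{-3/2}$, the sum of the beams converges in $H^1$ to a free wave of norm at most $CL_0^{-3/2}$. The solutions are equicontinuous in $H^{-1}$. After a further extraction, $u^{m_*}(t)$ converges weakly in $H^1$ for every $t\le0$, and strongly in $L^4$ by radial compactness. The limit $u$ solves Eq.~\eqref{nls}, and it belongs to $C((-\infty,0];H^1)$ by uniqueness. For each fixed $t$ we may extract convergent parameters $\lambda,\gamma$. The first bound in Eq.~\eqref{concl1} then passes to the limit by weak lower semicontinuity.

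No power is lost in the limit. Indeed, by weak convergence and conservation of the power,
\[
\limsup\|u^{m_*}(t)-u(t)\|_2^2=\limsup M(u^{m_*})-M(u)
\]
does not depend on $t$. For $t\in I_m$, Eq.~\eqref{concl1} bounds the left-hand side by $CL_m^{-7/2}$. Since $m$ is arbitrary, it vanishes. So the second bound in Eq.~\eqref{concl1} passes to the limit as well.

Recall that $\delta=3\Gamma\ell^{-4}$ and $L_m\le\ell\le2L_m$. Reversing time, we obtain Eqs.~\eqref{T1}--\eqref{T3}. The initial translation of time is harmless, because we may start in $(-2\pi,0]$ and $\ell$ is constant near the endpoints of each stage.
\end{proof}

\subsection{Range of parameter values}

For $g=g_0+g_1\cos\Omega t$, Theorem~\ref{main} applies to all $g_0<0$, $g_1\ne0$ and $\Omega>0$. The coefficient need not change sign. In the variables of Eq.~\eqref{phys} the initial width is comparable to $a_0=L_0/(2\Omega)^{1/2}$. Any frequency is therefore allowed if the soliton is wide enough, and any width is allowed if the frequency is high enough.

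In this case $\sigma^2=g_1^2/(2g_0^2)$, so Eq.~\eqref{T3} says that the width is proportional to $|g_1/\Omega|^{1/2}$ times the inverse fourth root of the excess power. This is the scaling predicted formally in Refs.~\cite{SU,ACKM}, now with an exact constant.

The error function of Ref.~\cite{MP} is the relative $L^2$ distance from $|u|$ to the Townes family. For our solutions it is at most $C(\Omega a_0^2)^{-3/4}$ for all $t\ge0$. After the free wave is subtracted, it tends to zero as $t\to\infty$.

\section{Conclusions}\label{concl}

Every nonconstant bounded periodic modulation with attractive mean supports a stabilized soliton of infinite lifetime. Apart from a small free wave, its profile converges to the Townes soliton. The power of the trapped part remains supercritical and obeys Eq.~\eqref{T3}, and its width can grow more slowly than any power of time. The beams transfer power only during windows that occupy a vanishing fraction of the time. Between the windows the soliton is held by the modulation.

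The theorem is an existence result for specially prepared radial data. It does not give a bounded width or an open set of data with infinite lifetime, and it does not describe the evolution of Gaussian data. The threshold $L_*$ supplied by the proof is far above the widths simulated in Ref.~\cite{MP}. We do not know the slowest possible growth of the width for a given modulation.

\end{document}
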